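\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\p}{\partial}
\newcommand{\ddb}{i\partial\bar{\partial}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\setlist{leftmargin=*}
\numberwithin{equation}{section}

\begin{document}
\title[A non-compactifiable K\"ahler surface]{A complete K\"ahler surface with positive Ricci curvature and infinite topological type}
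\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a complete simply connected K\"ahler surface with positive Ricci curvature and infinite second Betti number. It is not Zariski open in any compact complex manifold. This answers Yau's compactification problem in complex dimension two, the one dimension in which it was undecided. The surface is a smoothing of a toric orbifold with infinitely many singular points.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
A complex manifold is \emph{compactifiable} if it is biholomorphic to the complement of a closed analytic subset of a compact complex manifold. Since analytic pairs can be triangulated, a compactifiable manifold has the homotopy type of a finite complex. Problem 71 of Yau's list \cite{Yau} asks whether every complete K\"ahler manifold with positive Ricci curvature is compactifiable, with a K\"ahler compactification.

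In complex dimension one the answer is yes, because a complete non-compact oriented surface of positive curvature is conformal to $\C$ \cite{Hub}. In higher dimensions there are affirmative results under additional hypotheses on volume growth and curvature decay; see \cite{Mok,Liu}.

Without the K\"ahler condition, positive Ricci curvature allows infinite topological type already in real dimension four \cite{SY,Men}. Anderson, Kronheimer and LeBrun \cite{AKL} found K\"ahler surfaces of infinite topological type, but these are Ricci-flat. Recently Liu and Zhu \cite{LZ} answered Yau's question negatively in every complex dimension $n\geq3$. They solve a complex Monge-Amp\`ere equation with a positive prescribed Ricci form on a threefold of infinite topological type.

This article treats the remaining case $n=2$. A counterexample there gives one in every higher dimension, by taking products with copies of $\mathbb{P}^1$. One difficulty is that a smooth compact curve on a K\"ahler surface of positive Ricci curvature has self-intersection at least $-1$. This rules out the infinite chain of $(-2)$-curves in \cite{AKL}. We use instead an infinite chain of curves passing through orbifold points, and we remove those points by deformation rather than by resolution.

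\subsection{Main result}
Set $v_0:=(1,0)$ and $v_1:=(0,1)$. Given positive integers $n_1,n_2,\ldots$, define vectors $v_l=(-p_l,q_l)\in\Z^2$ by
\begin{equation}\label{rec}
h_l:=n_lq_l-p_l,\qquad v_{l+1}:=v_l+h_l\,(-n_l,1),\qquad l\geq1.
\end{equation}
The $n_l$ will grow so quickly that
\begin{equation}\label{growth}
n_{l+1}>n_l\qquad\text{and}\qquad h_{l+1}>h_l\geq5.
\end{equation}
Each $v_{l+1}$ is the image of $v_l$ under a unimodular shear, hence is primitive. Moreover, $q_l>0$ and $\det(v_l,v_{l+1})=h_l^2$ for $l\geq1$. The cones spanned by consecutive vectors therefore form an infinite fan, which defines a toric orbifold $\cX$. Let $D_l\subset\cX$ be the invariant curve corresponding to $v_l$. For $l\geq1$, it is compact and has negative self-intersection. The singular points of $\cX$ are the points $o_l:=D_l\cap D_{l+1}$, $l\geq1$.

\begin{mtheorem}\label{main}
The integers $n_l$ can be chosen so that the following hold.
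\begin{enumerate}[label=\textnormal{(\roman*)}]
\item There is a torus-invariant connected open set $Z\subset\cX$, containing $D_l$ for all $l\geq1$, which carries a complete orbifold K\"ahler metric of positive Ricci curvature.
\item There is a smooth complete K\"ahler surface $M$ of positive Ricci curvature, diffeomorphic to the result of replacing a small neighbourhood of each $o_l$ in $Z$ by the Milnor fibre of a smoothing of $o_l$.
\item $M$ is simply connected and $H_2(M,\Q)$ is infinite-dimensional. In particular, $M$ is not compactifiable.
\end{enumerate}
\end{mtheorem}

Thus Yau's question has a positive answer only in complex dimension one.

The metric in part (i) is built from the inside out. Each step adds one edge to the moment polygon and leaves the previous steps untouched. The recursion \eqref{rec} makes each $o_l$ a Wahl singularity \cite{Wah}, and this is what makes part (ii) possible. Finite chains of Wahl singularities on which the canonical class is non-positive occur in algebraic geometry as the N-resolutions of Tevelev and Urz\'ua \cite{TU}. We make no claim about curvature bounds on $M$, and we do not address the question for surfaces of finite topological type.

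No partial differential equation has to be solved. The ingredients and their origins are as follows.
\begin{itemize}
\item Consecutive steps are joined by a slowly varying family of K\"ahler cones. Necks of this kind go back, in Riemannian geometry, to Perelman \cite{Per} and Colding-Naber \cite{CN}. In our setting, two monotone quantities govern the existence of a neck.
\item A new edge is created with the orthotoric ansatz of Apostolov, Calderbank and Gauduchon \cite{ACG}. The resulting metric has a small cone angle along $D_0$, which we remove inside a thin tube. The width of the tube has to be chosen carefully to keep the Ricci curvature positive along $D_0$.
\item The local model for smoothing $o_l$ is a quotient of a Gibbons-Hawking space \cite{GH,Hit,Suv}, as in the gluing theorems of \cite{Spo,BR}. We perturb it explicitly to have positive Ricci curvature.
\item The global deformation is a mutation in the sense of \cite{Ilt}. Condition \eqref{growth} makes the smoothing of $o_l$ trivial outside a neighbourhood of $D_{l+1}$, so that infinitely many smoothings can be carried out in turn.
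\end{itemize}

\subsection{Outline of paper}
Section \ref{sec-prelim} recalls the description of toric metrics by convex functions and introduces the collars along which we glue. Section \ref{sec-glue} contains the two gluing results, Proposition \ref{neck} on necks and Proposition \ref{round} on removing a cone angle. They are combined with the orthotoric ansatz in Section \ref{sec-orb} to prove Theorem \ref{main}(i). In Section \ref{sec-smooth} we smooth the singular points and prove Theorem \ref{main}(ii) and (iii).

\section{Preliminaries}\label{sec-prelim}

\subsection{Toric K\"ahler metrics}
We take the following from \cite{Gui,Abr}. Let $Q\subset\R^2$ be a convex polygonal region. A \emph{label} of an edge is an affine function that vanishes on the edge and is positive in the interior of $Q$. Fix a label for each edge. A \emph{potential} on a relatively open subset of $Q$ is a function $u$ such that:
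\begin{itemize}
\item near each point, $u-\sum\ell\log\ell$ is smooth, where the sum is over the labels $\ell$ that vanish at the point;
\item $D^2u>0$ in the interior, and $u$ has positive second derivative along each open edge.
\end{itemize}
The matrix $H:=(D^2u)^{-1}$ then extends smoothly to the boundary, and
\[
\tfrac12\sum u_{ij}\,dx_idx_j+2\sum H_{ij}\,d\theta_id\theta_j
\]
is a K\"ahler metric with K\"ahler form $\sum dx_i\wedge d\theta_i$.

Suppose that the differentials of the labels are primitive integer vectors. Then this metric extends smoothly to the symplectic toric orbifold over $Q$. The map $\exp(\frac12\nabla u+i\theta)$ identifies this orbifold with an invariant open subset of the toric variety of the normal fan, and compact edges correspond to whole invariant curves. For arbitrary labels, the metric still extends smoothly over a neighbourhood of any given point of $Q$ after a change of lattice.

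The Ricci form is
\[
\sum dy_i\wedge d\theta_i,\qquad\text{where}\quad y_i:=-\sum_j\frac{\p H_{ij}}{\p x_j};
\]
see for example \cite{Leg}. So the eigenvalues of the Ricci endomorphism are those of the Jacobian matrix $Dy$.

\begin{definition}
A potential is \emph{positive} if $\tr Dy>0$ and $\det Dy>0$ everywhere, including at the boundary. Equivalently, its metric has positive Ricci curvature.
\end{definition}

We consider potentials modulo affine functions. Positivity is preserved by affine changes of coordinates, and by the \emph{dilation} $u\mapsto\Lambda u(\cdot/\Lambda)$, which multiplies the metric by $\Lambda$. On a compact set, it is also preserved by adding a smooth function of small $C^4$-norm.

\subsection{Collars}
A \emph{wedge} $(x_1,x_2)$ is a region $\{x_1,x_2\geq0\}$ with labels $x_1$ and $x_2$, in this order. Let $A$ be a smooth function on $[0,1]$, positive in the interior, with
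\[
A(0)=A(1)=0,\qquad b_1:=A'(0)>0,\qquad b_2:=-A'(1)>0.
\]
Define $k_A$ by $k_A''=1/A$ and $k_A(\frac12)=k_A'(\frac12)=0$, and set
\[
r:=b_1x_1+b_2x_2,\qquad z:=\frac{b_1x_1}{r},\qquad \sigma:=\frac{r^2}{2}.
\]
Given a positive function $F(\sigma)$, the \emph{Calabi potential} with data $(A,F)$ is
\[
u=r\,k_A(z)+U(r),\qquad U''=\frac rF .
\]
This is the ansatz of \cite{Cal}. Its Hessian is $r\,dz^2/A+r\,dr^2/F$. Write
\[
c:=\frac{dF}{d\sigma},\qquad \bar c:=\frac F\sigma .
\]
In the linear coordinates $(b_1x_1,b_2x_2)$, we have $H=rA\,e\otimes e+(F/r)\,e'\otimes e'$, where $e=(1,-1)$ and $e'=(z,1-z)$. Taking the divergence gives
\begin{equation}\label{calabi-y}
(b_1y_1,\,b_2y_2)=-A'(z)\,(1,-1)-c\,(z,1-z).
\end{equation}
The eigenvalues of $Dy$ are therefore $-dc/dr$ and $-(A''+c)/r$. Hence
\begin{equation}\label{calabi-pos}
\text{$u$ is positive}\iff F''<0\quad\text{and}\quad c<\min(-A'').
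\end{equation}
The choice $F=2\sigma$ gives a K\"ahler cone, with potential $r(k_A(z)+\log r)$.

Dilation replaces $F$ by $\Lambda^2F(\cdot/\Lambda^2)$. It preserves $A$, and it preserves the values of $c$ and $\bar c$ at corresponding points. A given Calabi potential also has more than one description: we may multiply $A$, $r$, $c$ and $\bar c$ by a common positive constant. The vector
\[
\alpha(A,c):=\left(\frac{b_1-c}{b_2},\ \frac{b_2-c}{b_1}\right)
\]
does not depend on the description. By \eqref{calabi-y}, $y=(-1,\alpha_1)$ on the edge $x_1=0$, and $y=(\alpha_2,-1)$ on the edge $x_2=0$.

\begin{definition}
A \emph{collar} $\cC$ is the germ of a positive Calabi potential along a segment $\{r=r_0\}$. Evaluate $c$ and $\bar c$ at $r_0$.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item $\cC$ is \emph{outgoing} if $c>0$. We then set $\alpha^{\rm out}(\cC):=\alpha(A,c)$.
\item $\cC$ is \emph{incoming} if $c<\bar c<\min(-A'')$. We then set $\alpha^{\rm in}(\cC):=\alpha(A,\bar c)$.
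\end{enumerate}
\end{definition}

Inequalities between vectors are understood componentwise.

\subsection{A normal form at a point}

\begin{lemma}\label{normal}
Let $\phi=|w|^2+\phi_4+O(|w|^5)$ be smooth near $0\in\C^2$, with $\phi_4$ a real homogeneous polynomial of degree four, and suppose that $\ddb\phi$ has positive Ricci curvature. Then $\phi$ can be changed inside any given neighbourhood of $0$ so as to equal $|w|^2-|w|^4$ near $0$, keeping the Ricci curvature positive and preserving all unitary symmetries of $\phi$.
\end{lemma}

\begin{proof}
The metric of $\phi_*:=|w|^2-|w|^4$ has positive Ricci curvature near $0$. Let $\chi_0$ be a cut-off function equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. Set $\chi:=\chi_0(\epsilon\log|w|)$ and consider $(1-\chi)\phi+\chi\phi_*$.

We have $|D^j\chi|\leq C_j\epsilon|w|^{-j}$ for $j\geq1$, and $\phi-\phi_*=O(|w|^4)$. So on the support of $\chi$, as $\epsilon\to0$, the new metric tends to the Euclidean one in $C^1$, and the fourth derivatives of its potential are $(1-\chi)D^4\phi(0)+\chi D^4\phi_*(0)+o(1)$. Up to $o(1)$, its Ricci form is thus a convex combination of the two positive Ricci forms at $0$.
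\end{proof}

\section{Two gluing results}\label{sec-glue}

\subsection{Necks}
We say that a collar $\cC_0$ \emph{can be joined} to a collar $\cC_1$ on the same wedge if, for all sufficiently large $\Lambda$, there is a positive potential on the quadrilateral between $\cC_0$ and the $\Lambda$-dilate of $\cC_1$ that extends both germs.

\begin{prop}\label{neck}
An outgoing collar $\cC_0$ can be joined to an incoming collar $\cC_1$ whenever $\alpha^{\rm out}(\cC_0)<\alpha^{\rm in}(\cC_1)$.
\end{prop}

\begin{proof}
We use subscripts for the data of the two collars, and begin with a special case.

\begin{claim}\label{same}
If two collars satisfy $A_0=A_1$ and $c_1<\bar c_1<c_0$, then $\cC_0$ can be joined to $\cC_1$.
\end{claim}

\begin{proof}[Proof of Claim \ref{same}]
Let the collars be located at $\sigma_0$ and $\sigma_1$. The slope of the secant from $(\sigma_0,F_0(\sigma_0))$ to $\Lambda^2(\sigma_1,F_1(\sigma_1))$ tends to $\bar c_1$ as $\Lambda\to\infty$. It therefore lies in $(c_1,c_0)$ for large $\Lambda$. Hence the two germs extend to a smooth function $F$ on $[\sigma_0,\Lambda^2\sigma_1]$ with $F''<0$. This function is positive and satisfies $F'\leq c_0<\min(-A_0'')$, so \eqref{calabi-pos} applies.
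\end{proof}

In the general case, choose the descriptions so that $c_0$ is slightly larger than $2$ and $\bar c_1$ is slightly smaller than $2$. Then
\[
A_0''<-2,\qquad A_1''<-2,\qquad \alpha(A_0,2)<\alpha(A_1,2).
\]
Let $\chi$ be a non-decreasing smooth function equal to $0$ near $s=0$ and to $1$ near $s=1$. For $s$ near $[0,1]$ and a small $\eta>0$ with $2/(1+\eta)>\bar c_1$, set
\[
A^s:=(1+\eta s)\big((1-\chi(s))A_0+\chi(s)A_1\big).
\]
Denote the associated objects by $b(s)$, $r_s$, $z_s$ and $k_s$. We have $(A^s)''<-2$.

For $c$ near $2$, each component of $\alpha((1-\chi)A_0+\chi A_1,c)$ is a fractional linear function of $\chi$ whose value at $1$ exceeds its value at $0$. It is therefore increasing in $\chi$, and it has negative derivative in $c$. It follows that $\frac{d}{ds}\alpha(A^s,2)>0$.

Let $Y^s$ be the map $y$ of the cone with data $(A^s,2\sigma)$. By \eqref{calabi-y}, its image is the segment of the line $\langle b(s),y\rangle=-2$ with endpoints $(-1,\alpha_1)$ and $(\alpha_2,-1)$. Differentiating this linear relation at the two endpoints shows that $\langle\dot b,\cdot\rangle<0$ at both of them, hence on the whole segment. Consequently
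\begin{equation}\label{mono}
\langle b(s),\p_sY^s\rangle=-\langle\dot b(s),Y^s\rangle>0.
\end{equation}

For small $\epsilon>0$, define $s=s(x)$ implicitly by $s=\epsilon\log r_s(x)$. On the quadrilateral $\{0\leq s\leq1\}$, set
\[
u_\epsilon(x):=r_s(x)\,k_s(z_s(x))+\frac1\epsilon\int_0^{s}r_{s'}(x)\,ds'.
\]

\begin{claim}\label{slow}
For small $\epsilon$, $u_\epsilon$ is a positive potential.
\end{claim}

\begin{proof}[Proof of Claim \ref{slow}]
Put $R:=x_1+x_2$, $w:=x_1/R$ and $\tau:=\epsilon\log R$. Then
\[
s=\tau+\epsilon\log\big(b_1(s)w+b_2(s)(1-w)\big),
\]
so $s$ is a smooth function of $(\tau,w,\epsilon)$, equal to $\tau$ at $\epsilon=0$. Splitting the integral at $\tau$, we obtain
\[
u_\epsilon=\frac1\epsilon\int_0^\tau r_{s'}(x)\,ds'+x_1\log w+x_2\log(1-w)+R\,f(\tau,w,\epsilon),
\]
with $f$ smooth, including at $\epsilon=0$ and at $w=0,1$. The Hessian of the first term is
\[
\frac{b_i(\tau)+b_j(\tau)}{R}-\frac{\langle b(\tau),x\rangle}{R^2}+\epsilon\,\frac{\langle\dot b(\tau),x\rangle}{R^2}.
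\]
The first two summands form the Hessian of $r_\tau\log R$ with $\tau$ frozen. Each derivative falling on $\tau$ produces a factor $\epsilon/R$. Therefore
\[
R\,D^2u_\epsilon=\operatorname{diag}\big(w^{-1},(1-w)^{-1}\big)+S(\tau,w,\epsilon),
\]
where $S$ is smooth and $S(\tau,\cdot,0)$ is the corresponding matrix for the cone $(A^\tau,2\sigma)$.

So for small $\epsilon$, $u_\epsilon$ is a potential and $y=Y(\tau,w,\epsilon)$, with $Y$ smooth and $Y(\tau,\cdot,0)=Y^\tau$. The function $R\tr Dy$ is within $O(\epsilon)$ of its value for the cone, which is positive since $(A^\tau)''<-2$. Moreover,
\[
\det Dy=-\epsilon R^{-2}\det(\p_\tau Y,\p_wY).
\]
At $\epsilon=0$, $\p_wY$ is a positive multiple of $(b_2,-b_1)$, by \eqref{calabi-y}. Hence $-\det(\p_\tau Y,\p_wY)$ is a positive multiple of the left-hand side of \eqref{mono}. The claim follows by compactness of the range of $(\tau,w)$.
\end{proof}

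Near $s=j\in\{0,1\}$, we have $A^s=(1+\eta s)A_j$. There $s$ depends only on the function $r$ associated with $A_j$. So, up to a linear function, $u_\epsilon$ is a Calabi potential with first datum $A_j$. Its function $\bar c=2/(rU'')$ is smooth in $(s,\epsilon)$ and equals $2/(1+\eta s)$ at $\epsilon=0$. Since $c-\bar c=\sigma\,d\bar c/d\sigma$, we get $c<\bar c$ and $c=\bar c+O(\epsilon)$ for small $\epsilon$.

Thus $c<\bar c<c_0$ at $s=0$, and $c>\bar c_1$ at $s=1$. Claim \ref{same} joins $\cC_0$ to the first end of $u_\epsilon$, and it joins the second end to $\cC_1$.
\end{proof}

\subsection{Removing a cone angle}
Let $(x,t)$ be affine coordinates and let $I$ be a compact interval. Let $u_0=x\log x+f$ be a positive potential near $\{0\}\times I$ in the half-plane $\{x\geq0\}$, with label $x$. For a smooth function $\varrho>0$ on $I$, set
\begin{equation}\label{m}
\kappa:=\frac{\varrho'}{\varrho},\qquad m(t):=\frac{\kappa(t)+f_{xt}(0,t)}{f_{tt}(0,t)}.
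\end{equation}
Let $g(s):=(1+s)\log(1+s)-s\log s$. Let $\chi$ be a cut-off function equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$.

\begin{prop}\label{round}
Suppose that $m'\geq0$, and let $\gamma\in(0,1)$. If $x_*>0$ is sufficiently small, and then $\epsilon>0$ is sufficiently small, the function
\[
u:=u_0+(1-\gamma)\,\chi\Big(\frac{x}{x_*\varrho}\Big)\,\delta\,g\Big(\frac x\delta\Big),\qquad \delta:=\epsilon\varrho(t),
\]
is a positive potential for the label $\gamma x$.
\end{prop}

\begin{proof}
Clearly $u-\gamma x\log x$ is smooth. On $\{x\geq x_*\varrho/2\}$, $u-u_0$ tends to zero in $C^4$ as $\epsilon\to0$. So we may work on $\{x\leq x_*\varrho/2\}$, where $\chi=1$. Set
\[
s:=\frac x\delta,\qquad X:=x+\delta,\qquad L:=\log(2+s),\qquad \beta:=(1-\gamma)\frac{\delta s}{\gamma+s}.
\]
In this proof, $E=O(\mathfrak m)$ means that $|(X\p_x)^i\p_t^jE|\leq C_{ij}\mathfrak m$ for all $i,j\geq0$, with constants independent of small $\epsilon$ and $x_*$. Note that $\beta=O(\delta)$, and that $\delta L\to0$ uniformly as $\epsilon\to0$.

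From $g''=-1/(s(1+s))$ and $g-sg'=\log(1+s)$, we find that
\[
u_{xx}=\frac1{x+\beta}+f_{xx},\qquad u_{xt}=f_{xt}+\frac{\kappa\beta}{x+\beta},\qquad u_{tt}=f_{tt}+O(\delta L).
\]
Here $\beta/(x+\beta)=(1-\gamma)/(1+s)=O(\delta/X)$. Put
\[
N:=\frac1{u_{xx}},\qquad P:=Nu_{xt},\qquad T:=\frac1{u_{tt}-Pu_{xt}},
\]
so that $H_{xx}=N+TP^2$, $H_{xt}=-TP$ and $H_{tt}=T$. A superscript $0$ will refer to $u_0$. Then $N$ and $P$ are $O(X)$, and
\[
N=N^0+\beta+O(\delta X),\qquad P=P^0+(\kappa+f_{xt})\beta+O(\delta X),\qquad T=T^0+O(\delta L).
\]
Also $T^0=1/f_{tt}(0,t)+O(X)$. In particular $u$ is a potential, and
\[
H_{xx}=H^0_{xx}+\beta+O(\delta LX),\quad H_{xt}=H^0_{xt}-m\beta+O(\delta LX),\quad H_{tt}=H^0_{tt}+O(\delta L).
\]
Taking the divergence gives
\[
y=y^0+\beta_x\,(-1,m)+O(\delta L),\qquad \beta_x=\frac{\gamma(1-\gamma)}{(\gamma+s)^2}.
\]

Let $K:=-\beta_{xx}=2\gamma(1-\gamma)\delta^{-1}(\gamma+s)^{-3}>0$. Since $\p_t\beta_x=\kappa xK$, we obtain
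\[
Dy=J+K\begin{pmatrix}1\\-m\end{pmatrix}\begin{pmatrix}1&-\kappa x\end{pmatrix},
\]
where
\[
J=Dy^0+\begin{pmatrix}0&0\\0&m'\beta_x\end{pmatrix}+\begin{pmatrix}O(\frac{L}{1+s})&O(\delta L)\\O(\frac{L}{1+s})&O(\delta L)\end{pmatrix}.
\]
Therefore
\begin{align*}
\tr Dy&=\tr J+K(1+m\kappa x),\\
\det Dy&=\det J+K\big(J_{22}+mJ_{12}+\kappa x(J_{21}+mJ_{11})\big).
\end{align*}

The matrix $J$ is uniformly bounded. On the edge $x=0$ we have $y^0_1=-1$, so $Dy^0$ is lower triangular there, with positive diagonal entries. As $m'\beta_x\geq0$, both coefficients of $K$ above are bounded below by a positive constant once $x_*$ and $\epsilon$ are small.

Now choose $S$ so large that $\tr J>0$ and $\det J>0$ on $\{s\geq S\}$ for all small $\epsilon$. This is possible because $J$ is close to $Dy^0$ there. Then $u$ is positive on $\{s\geq S\}$. On $\{s\leq S\}$, $K$ tends to infinity uniformly as $\epsilon\to0$, so $u$ is positive there too.
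\end{proof}

The next lemma shows that this operation is compatible with collars.

\begin{lemma}\label{homog}
Suppose that $u_0$ is a Calabi potential on a wedge with first label $x$ and vertex $(0,t_0)$, and write $r=b_xx+b_t(t-t_0)$ with $b_t>0$. Then $m\equiv b_x/b_t$ if and only if $\varrho$ is a constant multiple of $t-t_0$. In this case $u$ is again a Calabi potential, with the same $r$, $F$ and $b_2$, and with $b_1$ replaced by $b_1/\gamma$.
\end{lemma}

\begin{proof}
The function $f+x\log(t-t_0)-U(r)$ is smooth and homogeneous of degree one in $(x,t-t_0)$. Its derivatives $\p_t^2$ and $\p_t\p_x$ therefore vanish on $x=0$. So on this edge,
\[
f_{tt}=b_t^2U'',\qquad f_{xt}=b_xb_tU''-\frac1{t-t_0}.
\]
This gives the first assertion. For such a $\varrho$, the difference $u-u_0$ is homogeneous of degree one, so only $k_A$ changes. The new value of $b_1$ is read off from $r=(b_1/\gamma)(\gamma x)+b_2x_2$.
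\end{proof}

\section{Proof of Theorem \ref{main}(i): Construction of the orbifold metric}\label{sec-orb}

\subsection{Creating an edge}

\begin{lemma}\label{corner}
Let $\mu\in(0,\frac12)$. There exist $\mu'\in(0,2(1-\mu))$, $d>0$, and a positive potential on a quadrilateral with the following properties.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item Three consecutive sides are edges with labels $x$, $\ell:=\mu'x+\mu t-d$, and $t$.
\item Along the fourth side, the potential is an outgoing collar on the wedge $(x,t)$, with $b_2<c$ and $b_1/b_2\geq(1+\mu')/\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
For small $\nu\geq0$, let
\[
f(a):=a-\nu a^2-\tfrac12+\tfrac\nu3,
\]
so that $\int_0^1f=0$. For $\xi_0>1$, set
\[
F_1(\xi):=\int_{\xi_0}^\xi f,\qquad F_2(\eta):=-\int_0^\eta f.
\]
Let $\nu>0$, and consider the region $\xi_0\leq\xi\leq1/(2\nu)$, $0\leq\eta\leq1$, with affine coordinates $(\xi+\eta,\xi\eta)$. The function
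\[
u:=\int^\eta\frac{(a-\xi)(a-\eta)}{F_2(a)}\,da-\int^\xi\frac{(a-\xi)(a-\eta)}{F_1(a)}\,da
\]
has Hessian $(\xi-\eta)(d\xi^2/F_1+d\eta^2/F_2)$. This is the orthotoric ansatz \cite{ACG,Leg}. It is a potential for the labels
\[
x=\frac{(\xi-1)(1-\eta)}{f(1)},\qquad \ell=\frac{(\xi-\xi_0)(\xi_0-\eta)}{f(\xi_0)},\qquad t=\frac{\xi\eta}{|f(0)|}.
\]

Let $S:=(f(\xi)-f(\eta))/(\xi-\eta)$. Taking the divergence of $H$ gives
\[
y_1=-S,\qquad y_2=f(\eta)-\eta S=f(\xi)-\xi S.
\]
So the coordinate vectors $\p_\xi=(1,\eta)$ and $\p_\eta=(1,\xi)$ are eigenvectors of $Dy$, with eigenvalues $-\p_\xi S$ and $-\p_\eta S$. Both equal $\nu$. Hence $u$ is positive.

Expanding the products shows that
\[
\ell=\frac{\xi_0f(1)}{f(\xi_0)}\,x+\frac{(\xi_0-1)|f(0)|}{f(\xi_0)}\,t-\frac{\xi_0(\xi_0-1)}{f(\xi_0)}.
\]
At $\nu=0$, the coefficient of $t$ is $(\xi_0-1)/(2\xi_0-1)$, and the coefficients of $x$ and $t$ add up to $1$. The former function maps $(1,\infty)$ diffeomorphically onto $(0,\frac12)$. So for small $\nu$ we can choose $\xi_0$, smoothly in $\nu$, to make the coefficient of $t$ equal to $\mu$. The coefficient $\mu'$ of $x$ then tends to $1-\mu$ as $\nu\to0$. This gives (i).

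Dilate by the factor $\nu$, and set $r:=(x+t)/2$ and $z:=x/(x+t)$ in the dilated coordinates. On the band $\{\frac18\leq r\leq\frac38\}$, the functions $\nu\xi$ and $\eta$ are smooth in $(x,t,\nu)$, and at $\nu=0$ they equal $r$ and $1-z$. It follows that the Hessian minus $dx^2/x+dt^2/t$ is also smooth in $(x,t,\nu)$. At $\nu=0$, the Hessian is that of the Calabi potential with
\[
A=\tfrac12z(1-z),\qquad F=\tfrac12r^2-\tfrac13r^3,\qquad c=1-r.
\]
This potential is positive on the band, by \eqref{calabi-pos}. Modulo affine functions, its difference from $u$ tends to zero in $C^\infty$ as $\nu\to0$. We may therefore interpolate between the two on $\{\frac18\leq r\leq\frac3{16}\}$ without losing positivity. At $r=\frac14$ we obtain an outgoing collar with $\alpha^{\rm out}=(-\frac12,-\frac12)$.

Finally, choose $A$ with $A''<-2$, $b_2=\frac32$, and $b_1\geq2$ as large as required in (ii). For example, add a suitable strictly concave function to $z(1-z)$. Take $F=2\sigma-\sigma^2$ near $\sigma=\frac1{10}$, where $c=1.8$ and $\bar c=1.9$. This collar is both incoming and outgoing. It satisfies $b_2<c$ and $\alpha^{\rm in}>(-\frac12,-\frac12)$. Attaching it by Proposition \ref{neck} gives (ii).
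\end{proof}

\subsection{The inductive step}

\begin{prop}\label{step}
Let $v=(-p,q)$ with $q>0$, and let $(\ell_0,\ell)$ be a wedge with $d\ell_0=v_0$ and $d\ell=v$. Let $\cC$ be an outgoing collar on it with $\alpha_2^{\rm out}(\cC)<0$. For $n$ sufficiently large, set
\[
h:=nq-p,\qquad v':=v+h\,(-n,1).
\]
Then there exist an affine function $\ell'$ with $d\ell'=v'$, and a positive potential on a pentagon, such that:
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item the sides are, in cyclic order, the collar $\cC$, edges with labels $\ell$ and $\ell'$, an outgoing collar $\cC'$ on the wedge $(\ell_0,\ell')$, and an edge with label $\ell_0$;
\item $\alpha_2^{\rm out}(\cC')<0$;
\item the Riemannian distance between $\cC$ and $\cC'$ is at least $1$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $n$ so large that $h>\max\{q,2\}$ and
\begin{equation}\label{large}
\alpha^{\rm out}(\cC)<\Big(\frac h2-2,\ -\frac2h\Big).
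\end{equation}
This is possible because $\alpha_2^{\rm out}(\cC)<0$. With $\mu:=q/(q+h)<\frac12$, we have
\[
v=h(1-\mu)\,v_0+\mu\,v'.
\]
Apply Lemma \ref{corner} and set
\[
\gamma:=\frac{\mu'}{h(1-\mu)}<\frac2h .
\]
Place the quadrilateral in the plane so that $dx=v_0/\gamma$ and $dt=v'$. Its middle label then has differential $v$. After a translation, this label is $\ell$ and $\gamma x=\ell_0$. We will take $\ell'=t$, up to the final dilation.

Near the vertex $x=\ell=0$, a change of lattice turns the metric into a smooth torus-invariant metric on a ball in $\C^2$. By Lemma \ref{normal}, we may assume that it is $U(2)$-invariant near the origin. Near the vertex, the potential is then a Calabi potential on the wedge $(x,\ell)$, with
\[
A=z(1-z),\qquad r=x+\ell,\qquad F=r^2(1+O(r)).
\]
As $F$ is strictly concave in $\sigma$, we have $c<\bar c<2$ for small $r>0$, and $c\to2$ as $r\to0$. So we can fix small numbers $r_1<r_2$ with
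\begin{equation}\label{r12}
c(r_2)<\bar c(r_2)<c(r_1).
\end{equation}

We now change the label $x$ to $\gamma x$. Along the edge $x=0$ there are two Calabi regions. The first is the band $\{r_1\leq r\leq r_2\}$, where $b_x/b_t=(1+\mu')/\mu$. The second is the outgoing collar, where $b_x/b_t=b_1/b_2\geq(1+\mu')/\mu$. Hence there is a smooth non-decreasing function $m(t)$ that takes these two constant values near the two regions. Define $\varrho$ by \eqref{m}, and apply Proposition \ref{round} on an interval covering both regions. By Lemma \ref{homog}, the new potential is still of Calabi type in both.

The outgoing collar retains its values of $b_2$ and $c$, so it satisfies $\alpha_2^{\rm out}<0$. We call it $\cC'$.

On the band, we now have a positive Calabi potential on the wedge $(\ell_0,\ell)$, with the same $F$, with $(b_1,b_2)=(1/\gamma,1)$, and with a new function $A$. Positivity at $r_1$ gives $c(r_1)<\min(-A'')$. By \eqref{r12}, the germ along $\{r=r_2\}$ is therefore an incoming collar, and
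\[
\alpha^{\rm in}=\Big(\frac1\gamma-\bar c(r_2),\ \gamma\big(1-\bar c(r_2)\big)\Big)>\Big(\frac h2-2,\ -\frac2h\Big).
\]
Discard $\{r<r_2\}$. By \eqref{large} and Proposition \ref{neck}, $\cC$ can be joined to all sufficiently large dilates of what remains. A large enough dilation also gives (iii).
\end{proof}

\subsection{Completion of the proof of Theorem \ref{main}(i)}
Start with the metric $\ddb(|w|^2-|w|^4)$ on a small ball in $\C^2$. It corresponds to a positive Calabi potential on a triangle whose two edges have normals $v_0$ and $v_1$. Along the third side it is an outgoing collar with $b_1=b_2=1$ and $c$ close to $2$. Thus $\alpha_2^{\rm out}<0$.

Apply Proposition \ref{step} repeatedly, choosing each $n_l$ so large that \eqref{growth} also holds. The pieces fit together to give a positive potential on a convex region with one unbounded edge, of normal $v_0$, and with compact edges of normals $v_1,v_2,\ldots$. All the labels have primitive differentials. We therefore obtain an orbifold K\"ahler metric of positive Ricci curvature on an invariant open set $Z\subset\cX$ containing every $D_l$, $l\geq1$.

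A divergent path crosses all but finitely many of the pentagons. By Proposition \ref{step}(iii), it has infinite length. So the metric is complete.\qed

\section{Proof of Theorem \ref{main}(ii) and (iii): Smoothing the singular points}\label{sec-smooth}

\subsection{The singular points}\label{sec-coord}
Fix $l\geq1$ and write $h=h_l$, $q=q_l$ and $n=n_l$. Let $z$ and $z'$ be the characters of the complex torus with weights $(1,n)$ and $(0,1)$. They are coordinates on the torus. Their orders of vanishing are $(h,q)$ along $D_l$ and $(h,q+h)$ along $D_{l+1}$, and $\gcd(h,q)=1$. Setting
\[
\zeta:=z^{1/h},\qquad X:=z'\zeta^{-q},\qquad Y:=z/X,
\]
we identify the affine chart of $\cX$ centred at $o_l$ with $S_0/\Z_h$. Here
\[
S_\tau:=\{XY=\zeta^h-\tau\}\subset\C^3,
\]
and an $h$-th root of unity $\epsilon$ acts by $(X,Y,\zeta)\mapsto(\epsilon^{-q}X,\epsilon^qY,\epsilon\zeta)$. The action on $S_\tau$ is free for $\tau\neq0$.

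Orbifold coordinates $w$ at $o_l$ are given by $(X,Y,\zeta)=(w_2^h,w_1^h,w_1w_2)$. In this chart, $D_l=\{Y=0\}$ and $D_{l+1}=\{X=0\}$.

If a monomial $w^a\bar w^b$ is invariant under the orbifold group, then $a_1-b_1\equiv a_2-b_2$ modulo $h$. If moreover its degree is at most $4<h$, then both differences equal the same integer $j$, with $|j|\leq2$. Invariance then forces $h$ to divide $j$, so $a=b$. Hence, after subtracting a constant and rescaling $w_1$ and $w_2$, any orbifold K\"ahler potential at $o_l$ has the form required by Lemma \ref{normal}.

The order of $z$ along $D_{j+1}$ exceeds its order along $D_j$ by $h_j(n_l-n_j)$. So \eqref{growth} gives
\begin{equation}\label{pole}
\text{$z$ has a pole along $D_j$ for every $j\geq l+2$.}
\end{equation}

\subsection{The local model}
Convergence of functions on $S_\tau$ as $\tau\to0$ is understood in the charts $(X,\zeta)$ on $\{X\neq0\}$ and $(Y,\zeta)$ on $\{Y\neq0\}$.

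\begin{lemma}\label{model}
There exist $\delta>0$ and smooth $\Z_h$-invariant functions $\phi_\tau$ and $\Phi_\tau$ on $S_\tau$, $\tau>0$, with the following properties.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item As $\tau\to0$, $\phi_\tau\to|w|^2$ and $\Phi_\tau\to|w|^2-|w|^4$ smoothly on compact subsets of $S_0\setminus\{0\}$.
\item For every $\tau>0$, $\ddb\Phi_\tau$ is a K\"ahler form of positive Ricci curvature on the compact set $\{\phi_\tau\leq\delta\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the Gibbons-Hawking description of $S_\tau$ \cite{GH,Hit}. Let $a_1,\ldots,a_h$ be the $h$-th roots of $\tau$. Let $r_j$ be the distance from $(s,\zeta)$ to $(0,a_j)$ in $\R\times\C=\R^3$, and let $V:=\sum r_j^{-1}$. The equations
\[
|X|^2=\prod(r_j+s),\qquad |Y|^2=\prod(r_j-s)
\]
define a function $s$ on $S_\tau$, and $s$ and the $r_j$ are smooth on $S_\tau$. The function $\phi_\tau:=\frac2h\sum r_j$ is a potential for a Ricci-flat K\"ahler form $\omega_\tau$. On functions of $(s,\zeta)$, we have $\tr_{\omega_\tau}\ddb=\frac h2V^{-1}\Delta_{\R^3}$.

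Write $d_{ij}:=|a_i-a_j|$. In $\R^3$, direct differentiation gives
\[
\Delta(r_ir_j)=3\Big(\frac{r_i}{r_j}+\frac{r_j}{r_i}\Big)-\frac{d_{ij}^2}{r_ir_j},\qquad \Delta\log(r_i+r_j+d_{ij})=\frac1{r_ir_j}.
\]
Define, omitting the logarithm when $i=j$,
\[
G_\tau:=\frac4{h^2}\sum_{i,j}\Big(r_ir_j+d_{ij}^2\log(r_i+r_j+d_{ij})\Big).
\]
This function is smooth on $S_\tau$ and satisfies $\tr_{\omega_\tau}\ddb G_\tau=6\phi_\tau$. We set $\Phi_\tau:=\phi_\tau-G_\tau$. At $\tau=0$, all the $r_j$ equal $|w|^2/2$, and (i) follows.

The weighted dilations of $\C^3$ permute the surfaces $S_\tau$. They multiply $\phi_\tau$ by a constant, and $\ddb G_\tau$ by the square of that constant. The sets $\{\phi_\tau=1\}$ are non-empty only for bounded $\tau$, and the geometry near them converges smoothly as $\tau\to0$. By compactness and scaling,
\[
|\nabla^k\ddb G_\tau|_{\omega_\tau}\leq C_k\,\phi_\tau^{1-k/2}\qquad\text{for all $\tau>0$.}
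\]
So $\ddb\Phi_\tau>0$ where $\phi_\tau$ is small, and there
\[
\log\frac{(\ddb\Phi_\tau)^2}{\omega_\tau^2}=-6\phi_\tau+E,\qquad |\nabla^2E|\leq C\phi_\tau .
\]
The Ricci form of $\ddb\Phi_\tau$ is thus $6\omega_\tau+O(\phi_\tau)$, which proves (ii).
\end{proof}

For small $\tau$, $\{\phi_\tau\leq\delta\}$ is the Milnor fibre of the $A_{h-1}$ singularity. It is simply connected and has connected boundary. Its quotient by $\Z_h$ is the Milnor fibre in Theorem \ref{main}(ii).

\subsection{Smoothing one point}
Let $C_l:=\bigcup_{j>l}D_j$. We say that a complex orbifold $Z'$ \emph{contains} $C_l$ if there is a local biholomorphism from a neighbourhood of $C_l$ in $\cX$ to $Z'$ that is injective on $C_l$. We use the same letters for the images of the $D_j$ and $o_j$.

\begin{prop}\label{smooth}
Let $(Z',\omega)$ be a K\"ahler orbifold of positive Ricci curvature containing $C_l$. Let $O$ be a neighbourhood of $D_{l+1}$, let $B\subset O$ be a small ball about $o_l$, and let $\epsilon>0$. Then there is a K\"ahler orbifold $(Z'',\omega'')$ of positive Ricci curvature such that:
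\begin{enumerate}[label=\textnormal{(\roman*)}]
\item as a smooth orbifold, $Z''$ is obtained from $Z'$ by replacing a neighbourhood of $o_l$ in $B$ by the Milnor fibre;
\item the two K\"ahler structures agree outside $O$, and the metrics are $(1+\epsilon)$-bi-Lipschitz outside $B$;
\item $Z''$ contains $C_{l+1}$, with the same underlying curves.
\end{enumerate}
\end{prop}

\begin{proof}
Write $D:=D_{l+1}$ and shrink $O$ so that it is a neighbourhood of $D$ in $\cX$. Rescaling $w$ amounts to acting by an element of the complex torus. So by Section \ref{sec-coord} and Lemma \ref{normal}, we may assume that $\omega=\ddb(|w|^2-|w|^4)$ near $o_l$.

\emph{A potential near $D$.} The curve $D$ contracts to the quotient singularity defined by the cone spanned by $v_l$ and $v_{l+2}$. We may thus assume that $O\setminus D$ is a finite quotient of a punctured ball in $\C^2$. A closed positive $(1,1)$-form on a punctured ball in $\C^2$ extends across the centre as a closed positive current. Hence $\omega=\ddb\varphi$ on $O\setminus D$, for a function $\varphi$ that extends plurisubharmonically to $O$. By the support theorem, the current $\ddb\varphi-\omega$ on $O$ is a multiple of $[D]$; for these facts, see \cite[Chapter III]{Dem}. So near $o_l$,
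\[
\varphi=|w|^2-|w|^4+\kappa\log|X|^2+\operatorname{Re}\psi(X,Y,\zeta),
\]
with $\kappa$ a constant and $\psi$ holomorphic and $\Z_h$-invariant.

\emph{The deformation.} Cover $Z'$ by three open sets:
\begin{itemize}
\item a ball $O_1\subset B$ about $o_l$, on a neighbourhood of whose closure the last formula holds and $|w|^2<\delta$;
\item a relatively compact subset $O_2$ of the part of $O$ that lies in the affine chart centred at $o_{l+1}$;
\item a set $O_3$ whose closure is disjoint from $D$.
\end{itemize}
Then $Y\neq0$ on the closure of $O_1\cap O_2$, and $X\neq0$ on the closure of $O_1\cap O_3$. By \eqref{pole}, $1/z$ is holomorphic on the closure of $O_2\cap O_3$.

Replace $O_1$ by the corresponding sublevel set of $\phi_\tau$ in $S_\tau/\Z_h$. Glue it to $O_2$ by keeping $(Y,\zeta)$ fixed, and to $O_3$ by keeping $(X,\zeta)$ fixed. Glue $O_2$ to $O_3$ by the map
\[
\Psi_\tau:(z,z')\mapsto\big(z,\,(1-\tau/z)z'\big).
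\]
This map is the action of the element $1-\tau/z$ of the one-parameter subgroup $(-n,1)$. It is therefore holomorphic on $\cX$ wherever $1-\tau/z$ is holomorphic and non-zero.

The cocycle condition is the equation $XY=z-\tau$. All three transition maps tend smoothly to the original ones as $\tau\to0$. So, after the usual slight shrinking of the cover, they define a complex orbifold $Z_\tau$ for small $\tau>0$. Patching the charts with a partition of unity identifies $Z_\tau$, away from a Milnor fibre, with the complement of a small ball about $o_l$ in $Z'$. This identification is the identity outside $O_1\cup O_2$ and near $o_{l+1}$. The complex structures converge smoothly as $\tau\to0$.

By \eqref{pole}, $1/z$ is holomorphic near $C_{l+1}\setminus\{o_{l+1}\}$ and vanishes on this set. So $\Psi_\tau$ is a local biholomorphism near it, and fixes it pointwise. The chart $O_2$ near $o_{l+1}$, and the composition of $\Psi_\tau$ with the given map to $Z'$ near the rest of $C_{l+1}$, agree on their overlap. Thus $Z_\tau$ contains $C_{l+1}$. Since the transition maps fix these curves pointwise, the identification above can be chosen to fix them as well. This gives (i) and (iii).

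\emph{The metric.} On the three pieces, take the K\"ahler forms $\omega_1:=\ddb\Phi_\tau$, $\omega_2:=\omega$ and $\omega_3:=\omega$. Each has positive Ricci curvature, the first by Lemma \ref{model}. Inside $O$ and away from a curve, $\omega_j=\ddb\varphi_j$, where
\[
\varphi_1:=\Phi_\tau+\kappa\log|X|^2+\operatorname{Re}\psi,\qquad \varphi_2:=\varphi+\kappa\log|1-\tau/z|^2,\qquad \varphi_3:=\varphi .
\]
On the overlap of the first two pieces, we have
\[
\varphi_2=\big(\varphi-\kappa\log|z/Y|^2\big)+\kappa\log|X|^2,
\]
where $X=(z-\tau)/Y$ is the coordinate on $S_\tau$ and the bracket is smooth. So the logarithmic poles of $\varphi_1$ and $\varphi_2$ cancel. On the other two overlaps there are no poles. Hence every difference $\varphi_j-\varphi_k$ is smooth on its overlap. By Lemma \ref{model}(i), it tends to zero in $C^\infty$ as $\tau\to0$.

Let $\{\chi_k\}$ be a fixed partition of unity subordinate to the cover, with $\chi_1=1$ near the Milnor fibre. The forms
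\[
\omega_j+\ddb\sum_k\chi_k\,(\varphi_k-\varphi_j)
\]
agree on overlaps, so they define a closed $(1,1)$-form $\omega''$ on $Z_\tau$. It equals $\omega_1$ where $\chi_1=1$, and it equals $\omega$ outside $O_1\cup O_2$. On the remaining compact set, it converges smoothly to $\omega$. For small $\tau$, it is therefore a K\"ahler form of positive Ricci curvature satisfying (ii).
\end{proof}

\subsection{Completion of the proof of Theorem \ref{main}(ii) and (iii)}
Let $Z$ be as in Theorem \ref{main}(i). It contains $C_1$. Choose a locally finite family of relatively compact neighbourhoods of the curves $D_{l+1}$, $l\geq1$. Inside them, choose pairwise disjoint balls $B_l$ about the $o_l$, of diameter at most $2^{-l}$. Finally, choose $\epsilon_l>0$ with $\prod(1+\epsilon_l)\leq2$.

Apply Proposition \ref{smooth} for $l=1,2,\ldots$ in turn. Each compact set is affected by only finitely many steps. The process therefore defines a smooth K\"ahler surface $M$ of positive Ricci curvature, with the diffeomorphism type stated in (ii).

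Outside $\bigcup B_l$, the metrics of $M$ and $Z$ are $2$-bi-Lipschitz. Consider a path in $M$ with endpoints outside $\bigcup B_l$. Its passages through the modified balls can be replaced by paths in $Z$ of total length at most $\sum2^{-l}=1$. Hence $d_M\geq\frac12(d_Z-1)$ on such pairs of points. As $Z$ is complete, bounded sets in $M$ are relatively compact. So $M$ is complete, which proves (ii).

Let $Z^\circ$ be the complement in $Z$ of the replaced neighbourhoods. Its boundary components are lens spaces. By the Mayer-Vietoris sequence, $H_2(Z^\circ,\Q)\cong H_2(Z,\Q)$, and this group injects into $H_2(M,\Q)$. The curves $D_2,D_4,D_6,\ldots$ are pairwise disjoint and have non-zero self-intersection. Their classes in $H_2(Z,\Q)$ are therefore linearly independent. Thus $H_2(M,\Q)$ is infinite-dimensional, and $M$ is not compactifiable.

Lastly, $Z\setminus\bigcup_{l\geq2}D_l$ is a dense open subset of the regular part of $Z$. It is simply connected because $v_0$ and $v_1$ generate $\Z^2$, and its complement has real codimension two. So $Z^\circ$ is simply connected. The universal cover of each Milnor fibre has connected boundary, so the fundamental group of the fibre is generated by that of its boundary. By van Kampen's theorem, $M$ is simply connected. This proves (iii).\qed

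\end{document}
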